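# Small obstructions for treedepth and treewidth by exchanging cops

Claude

*Autonomous unpublished manuscript*

**Abstract.** We bound the size of the minimal graphs of given treedepth and of given treewidth. We prove that every graph of treedepth at least $d$ has an induced subgraph of treedepth $d$ with $2^{O(d)}$ vertices. This is optimal up to the constant in the exponent, and it establishes the asymptotic form of a conjecture of Dvořák, Giannopoulou and Thilikos (2012). The previous bound was $d^{O(d)}$. We also prove that every minor-minimal graph of treewidth $k$ has $2^{O(k^5)}$ vertices, whereas the bound of Lagergren (1998) is doubly exponential.

Both proofs turn a winning cop strategy on a proper minor into one on the whole graph. Cops standing in a well-attached region are exchanged for cops on its boundary, in such a way that no branch of the strategy becomes more expensive.

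**Keywords:** treedepth, treewidth, obstructions, cops and robber game, vertex exchange

## 1 Introduction

By the Graph Minor Theorem [13], every minor-closed class of graphs is described by finitely many excluded minors, called its *obstructions*. The theorem gives no bound on their size. For classes defined by a width parameter, such a bound tells us how large a part of a graph must be exhibited in order to account for its exact width.

Lagergren [10] proved that the obstructions for pathwidth $k$ have size $2^{O(k^4)}$, and that those for treewidth $k$ have size $2^{2^{O(k^5)}}$. Geelen, Gerards, Robertson and Whittle [8] obtained a bound of $2^{O(k)}$ for the branchwidth of matroids. To our knowledge, the doubly exponential bound for treewidth has not been improved, although treewidth and branchwidth differ only by a constant factor.

**Obstructions for treedepth.** For treedepth one can ask for more, because there are only finitely many obstructions even with respect to induced subgraphs. Call a graph *$d$-critical* if it has treedepth $d$ and all its proper induced subgraphs have smaller treedepth. The path on $2^{d-1}$ vertices is an example. Dvořák, Giannopoulou and Thilikos [6] proved a doubly exponential upper bound, and conjectured that no obstruction is larger than this path. Chen et al. [4] reduced the upper bound to $d^{O(d)}$. This left open whether the true growth is single-exponential.

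**Our contribution.** We show that it is (cf. Theorem 6).

> *Every $d$-critical graph has at most $6d\cdot 2^{24d}$ vertices.*

The bound also applies to the subgraph-minimal and minor-minimal graphs of treedepth $d$, since these are $d$-critical. For all three orders the maximum size is therefore $2^{\Theta(d)}$. We do not decide the conjecture in its exact form.

Our second result removes one exponential from Lagergren's bound (cf. Theorem 12).

> *Every minor-minimal graph of treewidth $k$ has at most $2^{O(k^5)}$ vertices.*

Here we have no matching lower bound.

**Proof techniques.** Our starting point is the work of Adler and Fluck [1] on the cops and robber game with bounded numbers of cops and placements. They make a winning strategy monotone by cleaning it up from the root downwards. Their key idea is a *vertex exchange*: each vertex that enters a branch of the strategy is paid for by one that leaves it, so that the depth is controlled in all branches at once.

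We use such an exchange to repair a different defect. Our strategy wins only on a proper minor, and we want it to win on the whole graph. We withdraw its cops from a region that is well attached to its boundary, and we spend them on the boundary instead. Afterwards it no longer matters that a piece of the region was missing.

For treedepth, the bound in [4] comes from showing that each node of an elimination tree has $d^{O(1)}$ children. We choose a different decomposition, guided by a potential that combines treedepth and boundary size. The exchange shows that a node has only $2^{O(r)}$ children at which the potential drops by $r$. The drops along a branch sum to $O(d)$.

For treewidth, we follow the induction on the order of separations from [8]. Its analogue for treewidth is obstructed by long narrow tubes. We exclude these by the pumping argument of Lagergren [10], and we show by uncrossing that a large region without long tubes permits the exchange.

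**Further related research.** Kanté, Kim, Kwon and Oum [9] bound the obstructions for matroid pathwidth and linear rank-width. If treedepth only has to be witnessed approximately, a few standard minors suffice [5]. For the complexity of computing treedepth we refer to [3]. The classes in which width and depth are bounded simultaneously are studied in [1, 7].

**Structure of the paper.** Section 2 contains definitions and standard facts. Section 3 proves the two exchange lemmas, and Section 4 applies the first of them to treedepth. Section 5 collects properties of treewidth obstructions, whose size is bounded in Section 6. Section 7 derives bounds on the number of obstructions.

## 2 Preliminaries

**Graphs and separations.** Graphs are finite and simple, and components are regarded as vertex sets. For $K\subseteq V(G)$, let $N(K)$ be the set of vertices outside $K$ with a neighbour in $K$. We call these vertices *adjacent to $K$*.

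A *separation* of $G$ is a partition $(A,Y,B)$ of $V(G)$, with empty parts allowed, such that no edge joins $A$ to $B$. Its *order* is $|Y|$. The *meet* and the *join* of separations $(A,Y,B)$ and $(A',Y',B')$ are the separations
$$(A\cap A',\,Y_\wedge,\,B\cup B')\qquad\text{and}\qquad(A\cup A',\,Y_\vee,\,B\cap B'),$$
whose middle parts consist of the remaining vertices. Counting gives the submodularity relation
$$|N(A\cap A')|+|N(B\cap B')|\le |Y_\wedge|+|Y_\vee|=|Y|+|Y'|.\tag{1}$$

A graph is *$(m,g)$-connected* if every separation $(A,Y,B)$ of order less than $m$ has $\min(|A|,|B|)\le g$. In such a graph,$$|N(K)|<m\ \text{ and }\ |V\setminus(K\cup N(K))|>g\quad\text{imply}\quad |K|\le g.\tag{2}$$

**Observation 1.** *Let $t\ge0$ and $Y,Z\subseteq V(G)$ with $|Z|>4t+2|Y|$. If no component of $G-Y$ contains more than half of $Z$, then there is a separation $(A,Y,B)$ with $|A\cap Z|>t$ and $|B\cap Z|>t$.*

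Indeed, let $A$ be a minimal union of components with $|A\cap Z|>t$. Then $|A\cap Z|\le\max(|Z|/2,2t)=|Z|/2$, and so $|B\cap Z|\ge|Z|/2-|Y|>t$.

**Treedepth.** An *elimination forest* of $G$ is a rooted forest on $V(G)$ in which every edge of $G$ joins an ancestor to a descendant. Its *height* is the maximum number of vertices on a path starting at a root. The *treedepth* $\operatorname{td}(G)$ is the minimum height of an elimination forest. We write $\operatorname{td}(K)$ for $\operatorname{td}(G[K])$.

The treedepth of a graph is the maximum over its components, and a connected graph satisfies $\operatorname{td}(G)=1+\min_v\operatorname{td}(G-v)$. Thus treedepth is the number of cops needed to catch the robber if cops are never lifted. The recursion shows that critical graphs are connected, and that every graph of treedepth at least $d$ has a $d$-critical induced subgraph. It also gives the following.

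**Observation 2.** *A connected graph containing two disjoint sets of treedepth at least $h$ has treedepth at least $h+1$.*

**Treewidth.** We use the usual definition of a tree decomposition $(T,\beta)$, together with three standard facts.

- Vertices that pairwise share a bag all lie in one bag.
- If $(P,S,Q)$ is a separation of $G$, then decompositions of $G[P\cup S]$ and $G[Q\cup S]$ that both have $S$ inside a bag can be joined to a decomposition of $G$.
- If $\operatorname{tw}(G)\le k$, then some set of at most $k+1$ vertices leaves only components with at most $|V(G)|/2$ vertices.

Whenever we discuss treewidth, $k\ge1$ is fixed, and a graph is *narrow* if its treewidth is less than $k$. A *$k$-obstruction* is a graph that is not narrow, but all of whose proper minors are. It is connected and has treewidth exactly $k$. For a separation $(P,S,Q)$, the *torso on $Q$* is obtained from $G[Q\cup S]$ by making $S$ a clique.

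A *$k$-haven* is a map $\eta$ that assigns to each set $X$ of at most $k$ vertices a component $\eta(X)$ of $G-X$, such that $X\subseteq X'$ implies $\eta(X')\subseteq\eta(X)$. It is a winning strategy for the robber against $k$ cops. We use the monotonicity of the classical game in the following form.

**Theorem 3** (Seymour and Thomas [14]). *A graph has a $k$-haven if and only if it is not narrow.*

## 3 Exchanging cops

We begin with depth. Let $S\subseteq V(G)$ be non-empty, and let $K_0,\dots,K_b$ be distinct components of $G-S$, each of treedepth at most $h$. Put
$$G'=G-K_0,\qquad U=K_1\cup\dots\cup K_b,\qquad \sigma(X)=|X\cap U|.$$
We call a component $M$ of $G'-X$ *good for $X$* if
$$|S\setminus(X\cup M)|\le \sigma(X)/4\qquad\text{and}\qquad \operatorname{td}(M)\ge h+1-\sigma(X)/2.$$
So $\sigma(X)$ counts the cops that we intend to withdraw, and a good component shows that they have achieved little.

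**Lemma 4** (exchange for depth). *Suppose that every $X\subseteq V(G')$ with $|S\setminus X|>\sigma(X)/2$ has a good component. Then $\operatorname{td}(G)=\operatorname{td}(G')$.*

*Proof.* Let $d'=\operatorname{td}(G')$. We follow one branch of an optimal strategy on $G'$. This gives sets $X_t$ with $|X_t|=t$, and components $M_t$ that are good for $X_t$, such that
$$t+\operatorname{td}(M_t)\le d'.\tag{3}$$
We write $\sigma_t=\sigma(X_t)$.

Let $X_0=\emptyset$, and let $M_0$ be good for it. Given $X_t$ and $M_t$, choose $q\in M_t$ with $\operatorname{td}(M_t\setminus\{q\})=\operatorname{td}(M_t)-1$, and put $X_{t+1}=X_t\cup\{q\}$. If $|S\setminus X_{t+1}|\le\sigma_{t+1}/2$, we stop and put $\ell=t+1$ and $M_\ell=\emptyset$.

Otherwise let $M_{t+1}$ be good for $X_{t+1}$. It contains more than $\sigma_{t+1}/4\ge\sigma_t/4$ vertices of $S\setminus X_t$, so it meets $M_t$. Hence $M_{t+1}\subseteq M_t\setminus\{q\}$, and (3) is maintained. The sets $M_t$ shrink, so the process stops.

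We now exchange the cops in $U$ for the vertices of $S$ that have left the branch. For $0\le t\le\ell$ put
$$Z_t=(X_t\setminus U)\cup(S\setminus M_t).$$
These sets increase with $t$, and $S\subseteq Z_\ell$. By goodness for $t<\ell$, and by the stopping rule for $t=\ell$,
$$|Z_t|=t-\sigma_t+|S\setminus(X_t\cup M_t)|\le t-\sigma_t/2.\tag{4}$$

With $M_{-1}=V(G')$, let
$$R_t=M_{t-1}\setminus(M_t\cup X_t\cup U\cup S)\qquad(0\le t\le\ell).$$
The sets $Z_\ell,K_0,\dots,K_b,R_0,\dots,R_\ell$ partition $V(G)$. By (3) and the choice of the vertices $q$, we have $\operatorname{td}(R_t)\le d'-t$.

We claim that $N(R_t)\subseteq Z_t$ in $G$. Let $w$ be a neighbour of $v\in R_t$. Since $v\notin S\cup U\cup K_0$, we have $w\notin U\cup K_0$. If $w\in X_t$, then $w\in Z_t$. Otherwise $w$ lies in the same component of $G'-X_t$ as $v$, and this component is contained in $M_{t-1}\setminus M_t$. Thus $w\in R_t$ or $w\in S\setminus M_t\subseteq Z_t$.

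Arrange $Z_\ell$ as a rooted path in which every $Z_t$ is an initial segment. Attach an optimal elimination forest of $G[R_t]$ below the last vertex of $Z_t$, or add it as separate trees if $Z_t=\emptyset$. Attach optimal elimination forests of $G[K_0],\dots,G[K_b]$ below the last vertex of $Z_\ell$. The result is an elimination forest of $G$.

By (4), the branches through $R_t$ have height at most $|Z_t|+d'-t\le d'$. All other branches have height at most
$$|Z_\ell|+h\le(\ell-1)+(h+1-\sigma_{\ell-1}/2)\le(\ell-1)+\operatorname{td}(M_{\ell-1})\le d'.$$
Hence $\operatorname{td}(G)\le d'$. The reverse inequality holds because $G'$ is a subgraph of $G$. ∎

For width, the exchange can be made separately in each position of the game, since Theorem 3 takes care of monotonicity. The next lemma plays the role that titanic sets play for branchwidth [12].

**Lemma 5** (exchange for width). *Let $(P,S,Q)$ be a separation of a narrow graph $J$, let $H=J[P\cup S]$, and let $Z\subseteq V(H)$. Suppose that for every $Y\subseteq V(H)$ with $|Y|<|S|$, some component $\kappa(Y)$ of $H-Y$ contains more than half of $Z$ and satisfies $|S\setminus\kappa(Y)|\le|Y|$. Then the torso on $Q$ is narrow.*

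*Proof.* Put $\kappa(Y)=\emptyset$ if $|Y|\ge|S|$. Then $|S\setminus\kappa(Y)|\le|Y|$ for all $Y$. Moreover, $Y\subseteq Y'$ implies $\kappa(Y')\subseteq\kappa(Y)$, because any two majorities of $Z$ intersect.

For $X\subseteq V(J)$ define
$$X^*=(X\cap Q)\cup\bigl(S\setminus\kappa(X\setminus Q)\bigr).$$
Then $|X^*|\le|X|$ and $X\cap(Q\cup S)\subseteq X^*$, and $X^*$ increases with $X$.

Suppose that the torso has a $k$-haven $\eta$, and let $|X|\le k$. Every edge of the torso that avoids $X^*$ is an edge of $J-X$, or has both ends in $\kappa(X\setminus Q)$, which is connected in $J-X$. Hence $\eta(X^*)$ lies in a single component $\eta'(X)$ of $J-X$.

If $X_1\subseteq X_2$, then $\eta(X_2^*)\subseteq\eta(X_1^*)$, and so $\eta'(X_2)\subseteq\eta'(X_1)$. Thus $\eta'$ is a $k$-haven of $J$, contrary to Theorem 3. The torso therefore has no $k$-haven, and it is narrow by Theorem 3. ∎

## 4 Bounding the obstructions for treedepth

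This section is devoted to the following theorem.

**Theorem 6.** *Every $d$-critical graph $G$ has at most $6d\cdot2^{24d}$ vertices.*

**The construction.** For a non-empty set $K$ inducing a connected subgraph of $G$, define
$$\varphi(K)=3\operatorname{td}(K)+|N(K)|,\qquad \psi(K)=\min_{\emptyset\ne X\subseteq K}\Bigl(|X|+\max_{K'}\varphi(K')\Bigr).$$
Here $K'$ ranges over the components of $G[K]-X$, and the empty maximum is $0$. All neighbourhoods are taken in $G$. Fix a set $X_K$ that attains the minimum.

Deleting a suitable single vertex from $K$ lowers the treedepth by one and adds at most one vertex to each neighbourhood. Hence
$$1\le\psi(K)\le\varphi(K)-1.\tag{5}$$

We define a rooted tree $\mathcal T$ whose nodes are vertex sets. The root is $V(G)$, and the children of a node $C$ are the components of $G[C]-X_C$. The sets $X_C$ partition $V(G)$. If $K$ is a child of $C$, then
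$$|X_C|+\varphi(K)\le\psi(C).\tag{6}$$

**The proof.** We first bound the number of children with large $\psi$, and then sum over the tree. A large value of $\psi(K)$ means that a few cops in $K$ can neither reduce its treedepth much nor cut off much of its boundary. Many components of this kind provide the good components needed in Lemma 4.

**Lemma 7.** *Let $S\subseteq V(G)$, and let $h,r\ge1$ be integers. The number of components $K$ of $G-S$ with*
$$\operatorname{td}(K)\le h\qquad\text{and}\qquad\psi(K)\ge3h+|S|-r$$
*is at most $f(r)=8(3r+1)(r/3+1)\,3^r$.*

*Proof.* Let $K$ be such a component, and let $X\subsetneq K$. Some component $K'$ of $G[K]-X$ satisfies $|X|+\varphi(K')\ge\psi(K)$. For $X\neq\emptyset$ this is the definition of $\psi$, and for $X=\emptyset$ it follows from (5). Since $N(K')\subseteq S\cup X$, we obtain
$$3\bigl(h-\operatorname{td}(K')\bigr)+|S\setminus N(K')|\le r+2|X|.\tag{7}$$
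Both terms on the left are non-negative. Taking $X=K$ in the definition of $\psi$ gives
$$|S|\le r+|K|.\tag{8}$$

Suppose that there are more than $f(r)$ such components. We pass to a more uniform subfamily. By (7) with $X=\emptyset$, their treedepths take at most $r/3+1$ values. We keep the components with the most frequent value $h'$.

Next, as long as some $s\in S$ is adjacent to at least one but fewer than two thirds of the remaining components, we discard those adjacent to $s$. Each step keeps more than a third of the family. It also produces a new vertex of $S$ that is adjacent to no remaining component. By (7) with $X=\emptyset$, there are at most $r$ steps.

We are left with components $K_0,\dots,K_b$ of treedepth $h'\le h$, where $b+1\ge24r+9$. Let $S'$ be the union of their neighbourhoods. It is non-empty because $G$ is connected, and each $K_i$ is a component of $G-S'$.

Every vertex of $S'$ is adjacent to at least two thirds of the $K_i$. Hence any two vertices of $S'$, distinct or not, are both adjacent to at least $(b+1)/3-1\ge8r+2$ of the components $K_1,\dots,K_b$.

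We check the hypothesis of Lemma 4 for $S'$ and $h'$. Let $X\subseteq V(G)\setminus K_0$, put $\sigma=\sigma(X)$, and assume that $|S'\setminus X|>\sigma/2$.

*Case 1: $\sigma\le8r$.* Any two vertices of $S'\setminus X$ are both adjacent to at least two of $K_1,\dots,K_b$ that avoid $X$. Thus the non-empty set $S'\setminus X$ lies in one component $M$ of $G-K_0-X$, and $M$ contains two of the $K_i$. By Observation 2 we have $\operatorname{td}(M)\ge h'+1$. So $M$ is good.

*Case 2: $\sigma>8r$.* Choose $i\ge1$ such that $x=|X\cap K_i|\le\sigma/b$. Since $b\ge16$,
$$r+2x\le\sigma/8+\sigma/8=\sigma/4.$$
If $K_i\subseteq X$, then (8) gives $|S'|\le r+x\le\sigma/4$, contrary to the assumption on $X$. So we can apply (7) to $X\cap K_i$ and obtain a component $K'$. Let $M$ be the component of $G-K_0-X$ containing $K'$. Then
$$|S'\setminus(X\cup M)|\le|S\setminus N(K')|\le\sigma/4.$$
Since $\sigma>8$, we also have $\operatorname{td}(M)\ge h-\sigma/12\ge h'+1-\sigma/2$. Again $M$ is good.

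Lemma 4 now gives $\operatorname{td}(G-K_0)=\operatorname{td}(G)$, which contradicts the criticality of $G$. ∎

*Proof of Theorem 6.* For a child $K$ of a node $C$ of $\mathcal T$, put
$$r(K)=\varphi(C)+|X_C|-\psi(K).$$
By (5) and (6), we have $r(K)\ge2|X_C|+2\ge4$.

The children of $C$ are components of $G-S$ for $S=N(C)\cup X_C$. They have treedepth at most $h=\operatorname{td}(C)$, and $3h+|S|=\varphi(C)+|X_C|$. By Lemma 7, at most $f(r)$ of them have $r(K)=r$.

We have $f(4)16^{-4}<0.3$, and $f(r+1)\le6f(r)$ for $r\ge4$. Therefore
$$\sum_{K\text{ child of }C}16^{-r(K)}\le\sum_{r\ge4}f(r)16^{-r}\le\frac{0.3}{1-3/8}<\frac12.\tag{9}$$

For a node $C$, let $\rho(C)$ be the sum of $r(K)$ over all non-root nodes $K$ on the path from the root to $C$. By (9), the values $16^{-\rho(C)}$ of the nodes at distance $j$ from the root sum to at most $2^{-j}$. Hence
$$\sum_{C}16^{-\rho(C)}\le2.$$

On the other hand, (6) gives
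$$r(K)\le\bigl(\varphi(C)+\psi(C)\bigr)-\bigl(\varphi(K)+\psi(K)\bigr)$$
for every child $K$ of $C$. These bounds telescope. The root has $\psi<\varphi=3d$, so $\rho(C)\le6d$ for every node $C$. It follows that $\mathcal T$ has at most $2\cdot16^{6d}$ nodes.

Finally, $\psi$ decreases along every branch, so $|X_C|\le\psi(C)\le3d$. The sets $X_C$ partition $V(G)$, and the theorem follows. ∎

## 5 Components, chains and submodularity

Throughout this section and the next, $G$ is a $k$-obstruction. We prepare the application of Lemma 5 with arguments that are essentially known. Proofs are included because we need particular forms of the statements.

The first lemma uses a marking argument like the one in [4].

**Lemma 8.** *For every $X\subseteq V(G)$, the graph $G-X$ has at most $k|X|^2+1$ components.*

*Proof.* For each pair of vertices of $X$, mark $k$ components adjacent to both, or all such components if there are fewer. Suppose that two components $C$ and $C'$ remain unmarked. Both $G-C$ and $G-C'$ are narrow. In both graphs, any two vertices $x,y\in N(C)$ are joined by $k$ internally disjoint paths through marked components.

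Consider a decomposition of either graph with bags of size at most $k$. The vertices $x$ and $y$ must share a bag. Otherwise, take the last bag containing $x$ on the way towards the bags containing $y$. Its other vertices, of which there are at most $k-1$, would separate $x$ from $y$.

Thus both decompositions have $N(C)$ inside a bag. Restrict the decomposition of $G-C'$ to $C\cup N(C)$ and join it to that of $G-C$. This shows that $G$ is narrow, a contradiction. ∎

The second lemma is a version for graphs of the Bixby–Coullard argument used in [8].

**Lemma 9.** *If $G$ is $(m,g)$-connected and $e=uv$ is an edge, then $G-e$ or $G/e$ is $(m,2g+m)$-connected.*

*Proof.* Suppose not. Then $G-e$ has a separation $(A,Y,B)$ with $|Y|<m$ and $|A|,|B|>2g+m$. The graph $G/e$ has such a separation too. Its middle part contains the contracted vertex, as $G$ is $(m,g)$-connected. This yields a separation $(A',Y',B')$ of $G$ with $u,v\in Y'$, $|Y'|\le m$ and $|A'|,|B'|>2g+m$.

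Call $A\cap A'$, $A\cap B'$, $B\cap A'$ and $B\cap B'$ the *corners*. They avoid $u$ and $v$, so their neighbourhoods in $G$ and in $G-e$ agree. By (1), one of $A\cap A'$ and $B\cap B'$ has fewer than $m$ neighbours. By (2), this corner has at most $g$ vertices, since $A'$ or $B'$ is disjoint from it and from its neighbourhood. Likewise, one of $A\cap B'$ and $B\cap A'$ has at most $g$ vertices.

These two small corners lie in a common set among $A,B,A',B'$. That set has at most $2g+m$ vertices, a contradiction. ∎

We turn to tubes. A *$j$-labelled graph* has $j$ distinct vertices labelled $1,\dots,j$. For two such graphs, $A\oplus B$ arises from their disjoint union by identifying equally labelled vertices.

We use the *typical sequences* of Bodlaender and Kloks [2, Section 3] through the following fact. The non-empty finite sequences over $\{0,\dots,k\}$ fall into at most $\frac83 4^k$ classes with this property: if $a$ and $a'$ are in the same class, then by repeating entries one obtains sequences of equal length with $a\le a'$ in every position. The next lemma is the standard consequence, cf. [2, 11].

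**Lemma 10.** *There is an integer $\nu=2^{O(k^3)}$ with the following property. Let $j\le2k+3$, and let $(A_i,B_i)$, for $1\le i<\nu$, be pairs of $j$-labelled graphs such that every $A_i\oplus B_i$ is narrow. Then $A_{i'}\oplus B_i$ is narrow for some $i<i'$.*

*Proof.* The case $j=0$ is immediate, so let $j\ge1$. We assign a type to each pair $(A,B)$ for which $A\oplus B$ is narrow.

Fix a decomposition $(T,\beta)$ of $A\oplus B$ with bags of size at most $k$. For each label, choose a node whose bag contains it. Let $T_0$ be the smallest subtree containing the chosen nodes. It has at most $j$ leaves, and we root it at one of them. For $t\in V(T_0)$, let $\lambda(t)$ be the set of labels in $\beta(t)$, and let $a(t)$ be the number of unlabelled vertices of $A$ in $\beta(t)$.

Delete from $T_0$ the edges incident with a node of degree at least three in $T_0$. There are at most $3j$ of them. Delete also the edges whose ends differ in $\lambda$. There are at most $j$ of these for each label, because the nodes containing a label form a subtree.

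What remains are $O(k^2)$ paths directed away from the root, on each of which $\lambda$ is constant. Each deleted edge leads from the last node of one path to the first node of another. The *type* of $(A,B)$ is the rooted tree formed by these paths, where each path is decorated with its value of $\lambda$ and with the class of its sequence $a$. There are $2^{O(k^3)}$ types.

Let $(A,B)$ and $(A',B')$ have the same type, with decompositions $(T,\beta)$ and $(T',\beta')$. We may replace a node by a path of copies with the same bag. In this way we arrange that $T_0=T_0'$, that $\lambda=\lambda'$, and that $a(t)\le a'(t)$ for all $t\in V(T_0)$.

Glue $T$ and $T'$ along $T_0$. Give each $t\in V(T_0)$ the bag
$$(\beta(t)\cap V(A))\cup(\beta'(t)\cap V(B')),$$
which has size at most $|\beta'(t)|\le k$. Restrict the other bags of $T$ to $V(A)$, and the other bags of $T'$ to $V(B')$.

All vertices and edges of $A\oplus B'$ are covered. The nodes containing an unlabelled vertex form a subtree of $T$ or of $T'$. The nodes containing a labelled vertex form the union of a subtree of $T$ and a subtree of $T'$, and these two subtrees meet in $T_0$. Hence $A\oplus B'$ is narrow.

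It suffices to take $\nu$ at least two larger than the number of types for every $j\le 2k+3$. ∎

A *chain* is a sequence of separations $(P_i,Y_i,Q_i)$ with $P_i\subsetneq P_{i+1}$ and $Q_i\supseteq Q_{i+1}$. Put
$$L=\nu^{2k+4}=2^{O(k^4)}.$$
The following is the pumping argument of [10].

**Lemma 11.** *There is no chain of $L$ separations of $G$ of order at most $2k+3$.*

*Proof.* Let $j\le2k+3$. We first show that in a chain of $\nu$ separations of order at most $j$, there cannot be $j$ disjoint $Y_1$–$Y_\nu$ paths.

Suppose that such paths exist. Every $Y_i$ separates $Y_1$ from $Y_\nu$, so it has size $j$ and meets each path exactly once. Label $Y_i$ according to the paths, and put $A_i=G[P_i\cup Y_i]$ and $B_i=G[Q_i\cup Y_i]$. Then $G=A_i\oplus B_i$. For $i\le i'$, contracting the subpaths between $Y_i$ and $Y_{i'}$ shows that $A_i$ is a minor of $A_{i'}$, with labels preserved.

Thus $A_i\oplus B_{i+1}$ is a minor of $G$. It has fewer vertices than $G$, so it is narrow. By Lemma 10, the graph $A_{i'}\oplus B_{i+1}$ is narrow for some $i<i'$. But it has $A_{i+1}\oplus B_{i+1}=G$ as a minor, a contradiction.

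We now show by induction on $j$ that there is no chain of $\nu^{j+1}$ separations of order at most $j$. For $j=0$ this is what we have just proved. For $j>0$, divide such a chain into $\nu^j$ consecutive blocks of length $\nu$.

Let $(P,Y,Q)$ and $(P',Y',Q')$ be the first and last members of a block. Apply Menger's theorem to $Y$ and $Y'$ in $G-P-Q'$. It yields a separation $(P'',Y'',Q'')$ of $G$ of order less than $j$, with $P\subseteq P''\subseteq P'$ and $Q\supseteq Q''\supseteq Q'$. These new separations form a chain of length $\nu^j$, contrary to the induction hypothesis. ∎

## 6 Bounding the obstructions for treewidth

We can now prove our second main result.

**Theorem 12.** *Every $k$-obstruction $G$ has at most $2^{O(k^5)}$ vertices.*

We show by induction on the order that every separation of order at most $k+1$ has a small side. For the induction step, let $1\le m\le k+1$, and assume that $G$ is $(m,g)$-connected. Put
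$$g'=2g+m,\qquad\gamma=g'+2m+2,\qquad\Delta=(2L+1)\gamma,$$
$$x=3^mLm+m+2,\qquad g^+=x+6\Delta(kx^2+1).$$

In the next lemma we delete or contract an edge on one side of a separation. We then show that the small separations within that side are close to a bounded number of representatives. A large set that no representative splits will serve as the set $Z$ in Lemma 5.

**Lemma 13.** *Let $(P,S,Q)$ be a separation of $G$ of order $m$ with $|P|,|Q|>g^+$. Then the torso on $Q$ is narrow.*

*Proof.* By Lemma 8, there is an edge $e=uv$ with both ends in $P$. By Lemma 9, some $J\in\{G-e,G/e\}$ is $(m,g')$-connected. The graph $J$ is narrow, and it has the same torso on $Q$ as $G$.

Let $E\subseteq V(J)$ consist of $u$ and $v$ if $J=G-e$, and of the contracted vertex otherwise. Thus $J-E=G-\{u,v\}$. Put $H=J-Q$.

A *cut* is a separation $(A,Y,B)$ of $H$ of order less than $m$. Its *size* is $|A|$, and its *trace* is $(A\cap S,Y\cap S,B\cap S)$. There are at most $3^m$ traces. Cuts with the same trace are almost nested.

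**Claim 14.** *If cuts $(A,Y,B)$ and $(A',Y',B')$ have the same trace and $|A|\le|A'|$, then $|A\setminus A'|\le g'+m$.*

*Proof of the claim.* The sets $A\cap B'$ and $B\cap A'$ avoid $S$, so their neighbourhoods in $H$ and in $J$ agree. By (1), one of them has fewer than $m$ neighbours. Since $|Q|>g'$, that set has at most $g'$ vertices by (2).

Hence one of $A\setminus A'$ and $A'\setminus A$ has at most $g'+m$ vertices. The former is not larger than the latter. ◁

Next we turn almost nested cuts into a chain.

**Claim 15.** *There are no $L$ cuts with the same trace whose sizes pairwise differ by more than $2L\gamma$.*

*Proof of the claim.* Suppose that $(A_i,Y_i,B_i)$, for $1\le i\le L$, are such cuts, listed by increasing size. Put
$$U_i=\bigcap_{j\ge i}A_j,\qquad W_i=\bigcap_{j\le i}B_j.$$
The sets $U_i$ increase and the sets $W_i$ decrease. By Claim 14,
$$|U_i|\ge|A_i|-(L-1)\gamma,\qquad|V(H)\setminus W_i|\le|A_i|+L\gamma.\tag{10}$$

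Call a separation $(A,Y,B)$ of $H$ *feasible for $i$* if $U_i\subseteq A$ and $W_i\subseteq B$. The $i$-th cut is feasible for $i$. Choose a feasible separation $(A_i^*,Y_i^*,B_i^*)$ of minimum order, and subject to this with $|A_i^*|-|B_i^*|$ minimum. Its order is less than $m$.

For $i<j$, the meet of the $i$-th and the $j$-th chosen separations is feasible for $i$, and their join is feasible for $j$. By (1), the order of the meet is therefore at most $|Y_i^*|$. By the second minimality condition, the meet equals the $i$-th chosen separation. Thus $A_i^*\subseteq A_j^*$ and $B_i^*\supseteq B_j^*$.

Now put
$$P_i=A_i^*\setminus(S\cup E),\qquad Q_i=(B_i^*\cup Q)\setminus(S\cup E).$$
These are the sides of a separation of $G$ of order at most $2m+1\le2k+3$. By (10) and $|S\cup E|\le\gamma$, the numbers $|P_i|$ and $|A_i|$ differ by at most $L\gamma$. So the sets $P_i$ increase strictly, and we have a chain of length $L$. This contradicts Lemma 11. ◁

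For each trace, choose a maximal family of cuts with that trace whose sizes pairwise differ by more than $2L\gamma$. Call these cuts *representatives*. Let $X\subseteq V(G)$ consist of $S$, the vertices $u$ and $v$, and the sets $Y\setminus E$ of all representatives $(A,Y,B)$. By Claim 15 we have $|X|\le x$.

By Lemma 8 and $|P|>g^+$, some component $Z\subseteq P$ of $G-X$ has more than $6\Delta$ vertices. The set $Z$ is connected in $H$, so it lies entirely on one side of every representative.

Let $(A',Y',B')$ be any cut. By maximality, some representative $(A,Y,B)$ has the same trace and a size that differs from $|A'|$ by at most $2L\gamma$. By Claim 14, both $A\setminus A'$ and $A'\setminus A$ have at most $\Delta$ vertices. If $Z\subseteq A$, then $|Z\cap B'|\le\Delta$. If $Z\subseteq B$, then $|Z\cap A'|\le\Delta$. So every cut has a side with at most $\Delta$ vertices of $Z$.

Now let $Y\subseteq V(H)$ with $|Y|<m$. By Observation 1 with $t=\Delta$, some component $\kappa(Y)$ of $H-Y$ contains more than half of $Z$. The set $\kappa(Y)\setminus S$ has more than $g'$ vertices. Its neighbourhood in $J$ is contained in $Y\cup(\kappa(Y)\cap S)$.

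Since $|Q|>g'$, property (2) shows that this neighbourhood has at least $m$ vertices. Hence $|\kappa(Y)\cap S|\ge m-|Y|$, that is, $|S\setminus\kappa(Y)|\le|Y|$. The hypothesis of Lemma 5 holds, and the torso on $Q$ is narrow. ∎

*Proof of Theorem 12.* As $G$ is connected, it is $(1,0)$-connected. Assume that it is $(m,g)$-connected, where $1\le m\le k+1$.

Suppose that a separation $(P,S,Q)$ of order $m$ has $|P|,|Q|>g^+$. By Lemma 13 and symmetry, both its torsos are narrow. Their decompositions have $S$ inside a bag, so they can be joined. Then $G$ is narrow, a contradiction. Since $g^+\ge g$, it follows that $G$ is $(m+1,g^+)$-connected.

We have $g^++1\le2^{O(k^4)}(g+1)$. After $k+1$ steps, $G$ is therefore $(k+2,g^*)$-connected for some $g^*=2^{O(k^5)}$.

Since $\operatorname{tw}(G)=k$, there is a set $Y$ of at most $k+1$ vertices such that no component of $G-Y$ contains more than half of $V(G)$. Observation 1 with $Z=V(G)$ and $t=g^*$ now gives $|V(G)|\le4g^*+2k+2$. ∎

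## 7 Excursion on counting obstructions

Bounds on the size of obstructions also limit their number. For treedepth, Dvořák, Giannopoulou and Thilikos [6] showed that exactly $\frac12 a(a+1)$ trees are minor-minimal graphs of treedepth $d$, where $a=2^{2^{d-2}-d+1}$ and $d\ge2$. Theorem 6 supplies an upper bound of the same form.

**Corollary 16.** *Up to isomorphism, there are $2^{2^{\Theta(d)}}$ minimal graphs of treedepth $d$, with respect to each of the minor, subgraph and induced subgraph orders. There are at most $2^{2^{O(k^5)}}$ minor-minimal graphs of treewidth $k$.*

*Proof.* There are at most $2^{n^2}$ graphs on $n$ vertices, so the upper bounds follow from Theorems 6 and 12. The trees counted in [6] are minimal for all three orders, which gives the lower bound. ∎

## 8 Conclusion

We determined the maximum size of a treedepth obstruction up to a constant factor in the exponent, and we reduced the bound for treewidth obstructions by one exponential. In both cases a large obstruction would contain a region so well attached to its boundary that the cops gain nothing by entering it. Exchanging those cops for cops on the boundary then contradicts minimality.

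We did not optimise the constant in Theorem 6, and the method does not appear to reach the conjectured value $2^{d-1}$. In Theorem 12, four of the five factors of $k$ in the exponent come from the bound on chains. It would be interesting to know whether treewidth obstructions have size $2^{O(k)}$, or even polynomial size. Finally, Lemmas 4 and 5 control depth and width separately. A common generalisation might bound the obstructions for the classes of [1, 7], in which one decomposition has to satisfy both restrictions.
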